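\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\po}{\partial\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Domination of the biharmonic Green function\\ by the harmonic one in a convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ and $g$ be the Dirichlet Green functions of $\Delta^2$ and $-\Delta$ in a bounded convex domain of $\RR^n$. We prove that $|\nabla_x\nabla_yG(x,y)|\le C g(x,y)$, where $C$ depends only on $n$. This gives a pointwise comparison principle for the biharmonic equation in all convex domains and all dimensions.
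\end{abstract}

\section{Introduction}

The size of a solution of the Poisson equation can be read off from any supersolution, whatever the shape of the domain. No such comparison is available for the biharmonic equation. Its Green function changes sign already in some ellipses (see \cite{GGS}), and the decay of solutions near corners or along thin parts of a domain has had to be studied separately in each geometry. We show that in a convex domain the comparison principle survives up to a constant: the gradient of a solution of the biharmonic problem is majorized by supersolutions of the Laplace equation.

Let $\Omega\subset\RR^n$, $n\ge2$, be a bounded domain, and let $d(x)=\dist(x,\RR^n\setminus\Omega)$. Write $\mathring W_2^k(\Omega)$ for the closure of $C_0^\infty(\Omega)$ in the Sobolev space $W_2^k(\Omega)$. We denote by $G$ and $g$ the Green functions of the problems
\[
\Delta^2u=f,\quad u\in\mathring W_2^2(\Omega),\qquad\text{and}\qquad -\Delta v=f,\quad v\in \mathring W_2^1(\Omega).
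\]

\begin{theorem}\label{main}
Let $\Omega$ be a bounded convex domain in $\RR^n$. For all distinct $x,y\in\Omega$ and $i,j\in\{0,1\}$,
\begin{equation}\label{e:main}
|\nabla_x^i\nabla_y^jG(x,y)|\le C\,d(x)^{1-i}d(y)^{1-j}g(x,y),
\end{equation}
where $C$ depends only on $n$. In particular,
\begin{equation}\label{e:mixed}
|\nabla_x\nabla_yG(x,y)|\le C\,g(x,y).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
In a bounded convex domain $\Omega\subset\RR^n$ the following statements hold with $C=C(n)$.
\begin{enumerate}
\item[\rm(a)] Let $F\in L^2(\Omega;\RR^n)$. If $u\in\mathring W_2^2(\Omega)$ and $v\in\mathring W_2^1(\Omega)$ satisfy $\Delta^2u=\operatorname{div}F$ and $-\Delta v=|F|$, then $|\nabla u|\le Cv$ a.e.
\item[\rm(b)] If $u\in\mathring W_2^2(\Omega)$ and $\Delta^2u=f\in L^2(\Omega)$, then $|u|\le C(-\Delta_D)^{-2}|f|$ a.e., where $\Delta_D$ is the Dirichlet Laplacian.
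\item[\rm(c)] Let $\po$ be smooth and let $\mu_x$ be the harmonic measure with pole $x$. If $u\in C^4(\bar\Omega)$ is biharmonic and $u=0$ on $\po$, then
\[
|\nabla u(x)|\le C\int_{\po}|\nabla u|\,d\mu_x,\qquad x\in\Omega.
\]
\end{enumerate}
\end{corollary}

By (a), every pointwise or weighted norm bound for Green potentials in convex domains passes to the gradient of the biharmonic solution. For $n=2$, (a) says that the velocity of a no-slip Stokes flow is at most an absolute constant times the Green potential of the modulus of the force. Part (b) bounds the deflection of a clamped plate by that of a plate with Navier conditions.

In smooth domains, pointwise bounds for $G$ are due to Krasovski\u\i\ \cite{Kr}, Dall'Acqua and Sweers \cite{DS}, and Grunau, Robert and Sweers \cite{GRS}. Their constants depend on the regularity of the boundary. Uniform bounds in domains with small holes are given in \cite{GR}, and bounds by powers of $|x-y|$ in arbitrary domains of low dimension in \cite{MM2}. Li \cite{Li} has recently shown that for $n\ge9$ even $|G|\le C|x-y|^{4-n}$ cannot hold uniformly over all domains.

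In convex domains, the Hessian of a solution is bounded. This was proved by Kozlov and Maz'ya \cite{KM1} for $n=2$ and by Mayboroda and Maz'ya \cite{MM1} for all $n$. Shen \cite{S} solved the $L^p$ Dirichlet problem in convex domains for $2\le p<\infty$. Kilty and Shen \cite{KS} used \cite{MM1} to obtain the Miranda--Agmon inequality $\|\nabla u\|_{L^\infty(\Omega)}\le C(\Omega)\|\nabla u\|_{L^\infty(\po)}$, which Pipher and Verchota \cite{PV} had established in three-dimensional Lipschitz domains. These results say that a biharmonic function behaves no worse in a convex domain than in a half-space. Theorem~\ref{main} compares it with a harmonic function in the same domain. It therefore also captures additional decay at edges, at vertices and in narrow parts, uniformly as the domain degenerates. Such decay has been studied in cones by means of operator pencils \cite{KMR}, at almost flat boundary points by asymptotic methods \cite{KM2}, and in the literature on Saint-Venant's principle \cite{HK,KKLO}.

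One re-entrant edge is enough to destroy \eqref{e:mixed}, even with a constant depending on $\Omega$. Suppose that near the origin $\Omega$ is the wedge $\{|\theta|<\alpha/2\}\times\RR^{n-2}$, where $(r,\theta)$ are polar coordinates in the plane and $\pi<\alpha<2\pi$. The equation $\sin s\alpha+s\sin\alpha=0$ has a root $s\in(1/2,\pi/\alpha)$. The function
\[
r^{1+s}\Big(\cos\tfrac{(1-s)\alpha}{2}\,\cos(1+s)\theta-\cos\tfrac{(1+s)\alpha}{2}\,\cos(1-s)\theta\Big)
\]
is biharmonic and has zero Dirichlet data on the faces. Multiplying it by cut-off functions of $r$ and of the edge variable, we get $u\in\mathring W_2^2(\Omega)$ such that $f=\Delta^2u$ belongs to $L^2(\Omega)$ and vanishes near the origin. Extend $f$ by zero. The field $F(x)=x\int_0^1f(tx)t^{n-1}dt$ has the same two properties, and $\operatorname{div}F=f$. The function $v$ in (a) is then $O(r^{\pi/\alpha})$ near the origin, while $\nabla u$ is not. Thus a polygon satisfies \eqref{e:mixed} if and only if it is convex.

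The proof starts from the idea of \cite{MM1} to test the equation with a weighted combination of $u$ and $x\cdot\nabla u$. We let the exponent of the weight follow the first Dirichlet eigenvalue of the spherical sections of $\Omega$. An identity on the sphere then shows that $\nabla u$ decays strictly faster than this eigenvalue prescribes for harmonic functions, unless the sections are hemispheres. The margin pays for the losses in two lower bounds for $g$. The first applies at scales where $\Omega$ contains a ball of comparable size, and the second at scales where $\Omega$ is thin. We make no claim about $\Delta^m$ with $m\ge3$.

\section{Global estimates}

Until the proof of Theorem~\ref{main} at the end of Section~5, $\Omega$ is a bounded convex domain with smooth boundary. No constant will depend on this smoothness. Functions on $\Omega$, and their derivatives computed in $\Omega$, are extended by zero. We write $B_r(x)$ for an open ball and put $B_r=B_r(O)$, where $O$ is the origin. The first Dirichlet eigenvalue of an open subset of $\RR^n$ or of $S^{n-1}$ is denoted by $\lambda_1$, and $\lambda_1(\emptyset)=\infty$. We shall often use that $d$ is concave in $\Omega$.

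Suppose that $O\in\po$, and introduce the coordinates $t=\log|x|^{-1}$, $\omega=x/|x|$. The sections
\[
\Gamma_t=\{\omega\in S^{n-1}:e^{-t}\omega\in\Omega\}
\]
increase with $t$ and exhaust an open hemisphere. Let $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ be the scalar product and norm in $L^2(S^{n-1})$, and let $\|\phi\|_1^2=\|\phi\|^2+\|\nabla_\omega\phi\|^2$. Denote by $\Lambda\ge0$ the Laplace--Beltrami operator taken with the minus sign, and put
\[
E(a)=a(a+n-2),\qquad P=\Lambda+\tfrac14(n-2)^2+1,\qquad z=a-2+\tfrac n2 .
\]
Then $\Delta^2(|x|^a\phi(\omega))=|x|^{a-4}\cA(a)\phi$, where
\begin{equation}\label{e:A}
\cA(a)=(\Lambda-E(a))(\Lambda-E(a-2))=(P-z^2)^2-4(P-1).
\end{equation}
We shall let $a$, and hence $z$, depend on $t$. For a function $w(t,\omega)$ and constants $\kappa\ge0$, $Z\ge1$, set
\begin{align*}
\cQ&=\ip{\cA(a)w}{w}+(2+4\kappa z)\ip{(P-z^2)w_t}{w_t}-4z^2\|w_t\|^2+(1+4\kappa z)\|w_{tt}\|^2,\\
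\cN_Z&=Z^4\|w\|^2+Z^2\big(\|\nabla_\omega w\|^2+\|w_t\|^2\big)+\|\nabla_\omega w_t\|^2+\|w_{tt}\|^2 .
\end{align*}
The brackets containing $\cA(a)$ and $P$ are understood as quadratic forms on $W_2^2(S^{n-1})$ and $W_2^1(S^{n-1})$.

\begin{lemma}\label{l:weight}
Let $O\in\po$, and let $u\in C^\infty(\bar\Omega)$ be supported in $B_1$, with $u=|\nabla u|=0$ on $\po$. Let $a\in C^\infty[0,\infty)$ satisfy
\[
\limsup_{t\to\infty}a(t)<2,\qquad |z|\le Z,\qquad \gamma:=|z'|+|z''|+|z'''|\le Z .
\]
Put $\psi(t)=\int_0^ta$ and $w=e^\psi u$. Then
\begin{equation}\label{e:weight}
\int_0^\infty\cQ\,dt\le\int_0^\infty\ip{e^{\psi-4t}\Delta^2u}{w+\kappa w_t}\,dt+C(n)\frac{1+\kappa Z}{Z^2}\int_0^\infty\gamma\,\cN_Z\,dt .
\end{equation}
\end{lemma}

\begin{proof}
We work in the image $\widetilde\Omega$ of $\Omega$ in the cylinder $\RR\times S^{n-1}$. Since $u$ vanishes to second order at $O$, the function $w$ and its derivatives of order at most four decay exponentially as $t\to\infty$. We have
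\[
e^{\psi-4t}\Delta^2u=\big[(P-2)^2-2P(z-\partial_t)^2+(z-\partial_t)^4\big]w=L_0w+L_1w+L_2w,
\]
where
\begin{align*}
L_0&=\cA(a)-(2P-6z^2)\partial_t^2+\partial_t^4,\qquad L_1=4z(P-z^2)\partial_t-4z\partial_t^3,\\
L_2&=2z'P-6z'\partial_t^2+(12zz'-4z'')\partial_t-6z^2z'+3z'^2+4zz''-z''' .
\end{align*}
Call an integral admissible if its modulus is bounded by the last term in \eqref{e:weight}. The pairing of $L_2w$ with $w+\kappa w_t$ is admissible, after one integration by parts in $\omega$.

Both $w$ and $\nabla w$ vanish on $\partial\widetilde\Omega$. We integrate by parts, noting that each term in which a derivative falls on $z$ is admissible. Up to such terms, the pairing of $L_0w$ with $w$ equals
\[
\int\Big(\ip{\cA(a)w}{w}+\ip{(2P-6z^2)w_t}{w_t}+\|w_{tt}\|^2\Big)dt,
\]
the pairing of $L_1w$ with $w$ is zero, and the pairing of $L_1w$ with $\kappa w_t$ equals
\[
\int4\kappa z\Big(\ip{(P-z^2)w_t}{w_t}+\|w_{tt}\|^2\Big)dt .
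\]
The sum of these expressions is $\int\cQ\,dt$.

It remains to pair $L_0w$ with $\kappa w_t$. Write $L_0=\widetilde\Delta^2+p_1\Lambda+p_2\partial_t^2+p_3$. Here $\widetilde\Delta=\partial_t^2-\Lambda$, and $p_1,p_2,p_3$ are polynomials in $z$ of degrees $2,2,4$. The last three terms give the admissible integral
\[
-\frac\kappa2\int\big(\partial_tp_1\|\nabla_\omega w\|^2+\partial_tp_2\|w_t\|^2+\partial_tp_3\|w\|^2\big)dt .
\]
Let $\nu$ be the outer normal to $\widetilde\Omega$ and $\nu_t$ its $t$-component. On the boundary $\partial_\nu w_t=\nu_t\widetilde\Delta w$, and $\nu_t\le0$ because the sections increase. By Green's formula,
\[
\int_{\widetilde\Omega}\widetilde\Delta^2w\,w_t=\int_{\widetilde\Omega}\widetilde\Delta w\,\widetilde\Delta w_t-\int_{\partial\widetilde\Omega}\nu_t(\widetilde\Delta w)^2=-\frac12\int_{\partial\widetilde\Omega}\nu_t(\widetilde\Delta w)^2\ge0 .
\]
This proves \eqref{e:weight}.
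\end{proof}

To bound $\cQ$ from below we need two facts about the sphere.

\begin{lemma}\label{l:uc}
Let $\phi\in W_2^2(S^{n-1})$, $s\in\RR$ and $M\ge1$. The following hold with $c=c(n,M)>0$.
\begin{enumerate}
\item[\rm(i)] If $\phi$ vanishes on a hemisphere and $|s|\le M$, then $\|(\Lambda-s)\phi\|\ge c\|\phi\|_1$.
\item[\rm(ii)] If $0<h\le1/2$, $\phi$ vanishes outside the band $\{|\omega_1|\le h\}$, and $|s|\le Mh^{-2}$, then $\|(\Lambda-s)\phi\|\ge c\,(h^{-2}\|\phi\|+h^{-1}\|\nabla_\omega\phi\|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) failed, compactness would give an eigenfunction of $\Lambda$ vanishing on a hemisphere. This is impossible, since eigenfunctions are analytic.

For (ii), put $\omega_1=\sin\theta$ and expand $\phi$ in spherical harmonics on $S^{n-2}$. (When $n=2$, treat the two arcs of the band separately and take $k=0$ below.) On a component with eigenvalue $k$, the operator $\Lambda-s$ acts as
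\[
-\partial_\theta^2+(n-2)\tan\theta\,\partial_\theta+k\cos^{-2}\theta-s .
\]
If $k\ge(M+1)h^{-2}$, its quadratic form is at least $h^{-2}$. Otherwise multiply the operator by $h^2$ and pass to the variable $\theta/h$. The result has bounded coefficients on a bounded interval, and the component of $\phi$ has zero Cauchy data at the endpoints, so Gronwall's inequality applies. Summing over the components gives $\|(\Lambda-s)\phi\|\ge ch^{-2}\|\phi\|$. The gradient is estimated by $\|\nabla_\omega\phi\|^2=\ip{(\Lambda-s)\phi}{\phi}+s\|\phi\|^2$.
\end{proof}

The next identity links the biharmonic exponent $\ell+1$ to the harmonic exponent $\ell$. The use of the derivatives of a clamped function as trial functions for the Laplacian goes back to Payne \cite{P}.

\begin{lemma}\label{l:id}
Let $\ell\ge1$ and $\phi\in W_2^2(S^{n-1})$. Let $V=\nabla_\omega\phi+(\ell+1)\phi\,\omega$, regarded as a map into $\RR^n$. Then
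\[
(\ell+1)\ip{\cA(\ell+1)\phi}{\phi}=2\big(\|\nabla_\omega V\|^2-E(\ell)\|V\|^2\big)+(\ell-1)\|(\Lambda-E(\ell+1))\phi\|^2 .
\]
\end{lemma}

\begin{proof}
Separating the tangential and normal components, we find
\[
|V|^2=|\nabla_\omega\phi|^2+(\ell+1)^2\phi^2,\qquad|\nabla_\omega V|^2=|\nabla^2_\omega\phi+(\ell+1)\phi I|^2+\ell^2|\nabla_\omega\phi|^2 .
\]
Bochner's formula gives $\|\nabla_\omega^2\phi\|^2=\|\Lambda\phi\|^2-(n-2)\|\nabla_\omega\phi\|^2$. Hence $\|\nabla_\omega V\|^2-E(\ell)\|V\|^2$ is the quadratic form of
\[
\Lambda^2-n(\ell+1)\Lambda-(\ell+1)^2(\ell-1)(\ell+n-1)=(\Lambda-E(\ell+1))(\Lambda+\ell^2-1).
\]
The assertion follows from \eqref{e:A} and the identity
\[
(\ell+1)(\Lambda-E(\ell-1))=2(\Lambda+\ell^2-1)+(\ell-1)(\Lambda-E(\ell+1)).\qedhere
\]
\end{proof}

\section{Local estimates: part I}

We say that $u$ is a \emph{solution in a ball} $B$ if $u\in C^\infty(\bar\Omega\cap B)$, $\Delta^2u=0$ in $\Omega\cap B$, and $u=|\nabla u|=0$ on $\po\cap B$. By the Caccioppoli inequality, the $W_2^2$ norm of such a function in a smaller concentric ball is at most $C\|u\|_{L^2(B)}$, where $C$ depends only on $n$ and the two radii.

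\begin{lemma}\label{l:decay}
Let $O\in\po$ and let $u$ be a solution in $B_2$. Suppose that $\beta:[0,\infty)\to[0,M]$ is nonincreasing and $\lambda_1(\Gamma_t)\ge E(1+\beta(t))$. There are $\eps\in(0,1)$ and $C$, depending only on $n$ and $M$, such that
\[
|u(x)|\le C|x|^2\exp\Big(-(1+\eps)\int_0^\tau\beta\,dt\Big)\|u\|_{L^2(B_2)}
\]
whenever $|x|=d(x)=e^{-\tau}\le1/10$.
\end{lemma}

\begin{proof}
Fix $t$, and put $\ell=1+\beta(t)$ and $a^*=2+(1+2\eps)\beta(t)$. For $a=\ell+1$ we have $P-z^2=\Lambda-E(\ell)+1$. Therefore, if $\eps$ is small and $3/2\le a\le a^*$, then $1/2\le z\le C$ and
\begin{equation}\label{e:P}
c\|\phi\|_1^2\le\ip{(P-z^2)\phi}{\phi}\le C\|\phi\|_1^2,\qquad\phi\in\mathring W_2^1(\Gamma_t).
\end{equation}
Let $\phi\in C^{1,1}(S^{n-1})$ vanish with its gradient outside $\Gamma_t$. The components of the map $V$ in Lemma~\ref{l:id} belong to $\mathring W_2^1(\Gamma_t)$. That lemma and Lemma~\ref{l:uc}(i) give
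\[
\ip{\cA(\ell+1)\phi}{\phi}\ge c\beta(t)\|\phi\|_1^2 .
\]
Now $\partial_a\cA=-4z(P-z^2)$. The upper bound in \eqref{e:P} shows that $\ip{\cA(a^*)\phi}{\phi}\ge0$ if $\eps$ is small enough, and the lower bound then gives
\begin{equation}\label{e:Apos}
\ip{\cA(a)\phi}{\phi}\ge c(a^*-a)\|\phi\|_1^2,\qquad3/2\le a\le a^* .
\end{equation}

We now choose the weight. Take $0\le k\in C_0^\infty(0,1)$ with integral one. For $0<\delta\le1/2$ put
\[
\tilde\beta(t)=\delta\int\beta(s)k(\delta(s-t))\,ds,\qquad\chi(t)=\frac{\delta}{1+e^{-\delta(t-\tau)}},\qquad a=2+(1+\eps)\tilde\beta-\chi .
\]
Since the sections exhaust a hemisphere, $\beta(t)\to0$ and $a(t)\to2-\delta$ as $t\to\infty$. By the monotonicity of $\beta$,
\[
a^*-a\ge\sigma:=\eps\beta+\chi,\qquad\gamma\le C\delta\eps^{-1}\sigma,\qquad\psi(\tau)\ge2\tau+(1+\eps)\int_0^\tau\beta\,dt-\frac C\delta .
\]

Apply Lemma~\ref{l:weight} to $\zeta u$, where $\zeta(t)$ is smooth, vanishes for $t\le1/2$ and equals one for $t\ge1$. Here $Z=Z(n,M)$. If $\kappa=\kappa(n,M)$ is large, \eqref{e:P} and \eqref{e:Apos} give $\cQ\ge c\sigma\cN_Z$. The last term in \eqref{e:weight} is thus absorbed by the left side once $\delta=\delta(n,M)$ is small.

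The function $\Delta^2(\zeta u)=[\Delta^2,\zeta]u$ is supported where $1/2\le t\le1$, and it involves at most three derivatives of $u$. As $w+\kappa w_t=0$ on the boundary, one integration by parts and the Caccioppoli inequality yield
\[
\int_0^\infty\sigma\|w\|^2dt\le C\|u\|_{L^2(B_2)}^2 .
\]
For $|t-\tau|\le1$ we have $\sigma\ge c$ and $|\psi(t)-\psi(\tau)|\le C$. The interior estimate for biharmonic functions in $B_{|x|/2}(x)$ completes the proof.
\end{proof}

The choice $\beta=0$ is always allowed, and it recovers the estimate of \cite{MM1} in the following form. If $x\in\Omega$ and $u$ is a solution in $B_R(x)$, then
\begin{equation}\label{e:MM}
|u(x)|\le C(n)\min\{1,d(x)/R\}^2R^{-n/2}\|u\|_{L^2(B_R(x))}.
\end{equation}
For $d(x)>R/40$ this is the interior estimate. For $d(x)\le R/40$, place $O$ at a boundary point nearest to $x$, rescale so that $R=4$, and apply the lemma.

We turn to the matching lower bound for harmonic functions.

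\begin{lemma}\label{l:harm}
Let $O\in\po$, $|x^*|=1$ and $d(x^*)\ge1/M$. Define $\beta\ge0$ on $[0,\infty)$ by $E(1+\beta(t))=\lambda_1(\Gamma_t)$. Let $v$ be positive and harmonic in $\Omega\cap B_4$ and vanish on $\po\cap B_4$. Then $\beta\le C(n,M)$, and for all $\eps\in(0,1)$ and $\tau\ge0$,
\[
v(e^{-\tau}x^*)\ge c(n,M,\eps)\,v(x^*)\exp\Big(-\tau-(1+\eps)\int_0^\tau\beta\,dt\Big).
\]
\end{lemma}

\begin{proof}
The section $\Gamma_0$ contains a cap of radius comparable to $1/M$, so $\beta$ is bounded. For $r\le1$ the convex sets $r^{-1}(\Omega\cap B_{4r})$ contain a ball of radius $1/M$, and hence are uniformly Lipschitz. We may therefore use the Carleson estimate and the boundary Harnack principle \cite{JK} in the following form. If $h>0$ is harmonic in $\Omega\cap B_{2r}$ and vanishes on $\po\cap B_{2r}$, then
\begin{equation}\label{e:BHP}
\frac{h}{h(rx^*)}\le C\frac{v}{v(rx^*)}\le C'\qquad\text{in }\Omega\cap\bar B_r,
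\end{equation}
with constants depending only on $n$ and $M$.

For $j=0,1,\dots$ put $\ell_j=1+\beta(j)$. Let $\phi_j\ge0$ be a first eigenfunction of $\Gamma_j$ with $\|\phi_j\|=1$. Extended by zero, it satisfies $\Lambda\phi_j\le E(\ell_j)\phi_j$ weakly on the sphere. For $t>j$ define
\[
m_j(t)=\int_{S^{n-1}}v(e^{-t}\omega)\phi_j(\omega)\,d\omega .
\]
We claim that, for nonnegative integers $i,j,k$,
\begin{gather}
m_j(k+1)\ge e^{-\ell_j}m_j(k),\qquad j<k,\label{e:m1}\\
c\,v(e^{-k}x^*)\le m_j(k)\le C\,v(e^{-k}x^*),\qquad j<k,\label{e:m2}\\
m_i(k)\le\big(1+C\sqrt{\beta(i)}\big)m_j(k),\qquad i<j<k.\label{e:m3}
\end{gather}

The function $f(r)=r^{-\ell_j}m_j(\log r^{-1})$ is positive for $0<r<e^{-j}$. The equation $\Delta v=0$ and the inequality for $\phi_j$ give $(r^{n-1+2\ell_j}f')'\le0$. If $f'$ were positive at some point, $f$ would tend to $-\infty$ as $r\to0$. Thus $f'\le0$, which proves \eqref{e:m1}.

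The upper bound in \eqref{e:m2} follows from \eqref{e:BHP}. For the lower bound let $r=e^{-k}$. The function $(|x|/r)^{\ell_j}\phi_j(x/|x|)$ is subharmonic in $\RR^n$, so it is at most $C$ in $B_{2r}$ by the mean value inequality. It vanishes on $\po\cap B_{2r}$. Hence it is at most $Ch$, where $h$ is the harmonic measure of $\Omega\cap\partial B_{2r}$ in $\Omega\cap B_{2r}$. By \eqref{e:BHP}, $\phi_j(\omega)\le Cv(r\omega)/v(rx^*)$. Multiplying by $\phi_j$ and integrating, we obtain \eqref{e:m2}.

Let $\phi_\infty>0$ be the normalized first eigenfunction of the hemisphere containing the sections. The first two Dirichlet eigenvalues of a hemisphere are $n-1$ and $2n$, so
\[
E(\ell_j)-(n-1)\ge(n+1)\big(1-\ip{\phi_j}{\phi_\infty}^2\big)\ge\tfrac{n+1}2\|\phi_j-\phi_\infty\|^2 .
\]
Hence $\|\phi_i-\phi_j\|\le C\sqrt{\beta(i)}$ for $i<j$. Together with \eqref{e:BHP} and \eqref{e:m2}, this gives \eqref{e:m3}.

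Put $j_0=0$, and let $j_{p+1}$ be the first integer $j$ with $\beta(j)<\beta(j_p)/(1+\eps)$, or $\infty$ if there is none. For $j_p\le j<j_{p+1}$, we pass from $k=j+1$ to $k=j+2$ by applying \eqref{e:m1} to $m_{j_p}$. Here $\ell_{j_p}\le1+(1+\eps)\beta(j)$. At $k=j_{p+1}+1$ we replace $m_{j_p}$ by $m_{j_{p+1}}$, using \eqref{e:m3}. The numbers $\beta(j_p)$ decrease geometrically, so the product of the factors $1+C\sqrt{\beta(j_p)}$ is at most $C(n,M,\eps)$. By \eqref{e:m2},
\[
v(e^{-k}x^*)\ge c\,v(e^{-1}x^*)\exp\Big(-\sum_{j=0}^{k-2}\big(1+(1+\eps)\beta(j)\big)\Big).
\]
The lemma follows from the monotonicity of $\beta$ and Harnack's inequality.
\end{proof}

The two lemmas combine into a boundary Harnack inequality between biharmonic and harmonic functions.

\begin{proposition}\label{p:BH}
Let $x\in\Omega$, and let $x^*$ be a maximum point of $d$ in $\bar B_R(x)$. Assume that $d(x^*)\ge R/M$. Let $u$ be a solution in $B=B_{10R}(x)$, and let $v>0$ be harmonic in $\Omega\cap B$ and vanish on $\po\cap B$. Then
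\[
\frac{|u(x)|}{d(x)v(x)}\le C(n,M)\,\frac{\sup_B|u|}{d(x^*)v(x^*)} .
\]
\end{proposition}

\begin{proof}
If $d(x)\ge d(x^*)/10$, apply Harnack's inequality along $[x,x^*]$. Otherwise $d(x)<R/9$. Place $O$ at a boundary point nearest to $x$, so that $d(x^*)\le|x^*|\le2R$, and rescale so that $|x^*|=1$. Then $|x|=d(x)<1/10$, $1/(2M)\le d(x^*)\le1$ and $B_4\subset B$. Use Lemma~\ref{l:decay} with the function $\beta$ of Lemma~\ref{l:harm}, and then Lemma~\ref{l:harm} with the resulting $\eps$. This gives
\[
|u(x)|\le C\,d(x)\,\frac{v(|x|x^*)}{v(x^*)}\,\sup_B|u| .
\]
On the segment from $x$ to $|x|x^*$ we have $d\ge|x|/(2M)$. Hence $v(|x|x^*)\le Cv(x)$.
\end{proof}

\section{Local estimates: part II}

This section deals with the scales at which $\Omega$ is thin. We use three classical facts about a bounded convex domain $D$ with inradius $\rho$. First, $1/(4\rho^2)\le\lambda_1(D)\le C(n)/\rho^2$, by Hardy's inequality and domain monotonicity. Second, $D$ lies in a slab of width $C(n)\rho$, by John's theorem. Third, by a theorem of Brascamp and Lieb \cite{BL}, any two such domains satisfy
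\begin{equation}\label{e:BL}
\lambda_1((1-s)D+sD')\le(1-s)\lambda_1(D)+s\lambda_1(D'),\qquad0\le s\le1 .
\end{equation}

The first lemma is a Saint-Venant estimate. What matters is that its rate is strictly larger than $\sqrt{\lambda_1}$.

\begin{lemma}\label{l:SV}
There are $\eps_0>0$ and $K>\lambda_1(B_1)^{1/2}$, depending only on $n$, with the following property. If $x\in\Omega$, $u$ is a solution in $B_L(x)$, and $\lambda_1(\Omega\cap B_L(x))\ge K^2/L^2$, then
\[
|u(x)|\le e^{-(1+\eps_0)K}\sup_{B_L(x)}|u| .
\]
\end{lemma}

\begin{proof}
We may assume that $L=1$ and $\sup|u|=1$. We shall choose $\eps=\eps(n)\le1/3$, and $K$ will be large in terms of $n$ and $\eps$.

The set $D=\Omega\cap B_1(x)$ lies in a slab of width $C(n)/K$, and $d(x)\le C(n)/K$. Place $O$ at a boundary point nearest to $x$. Then $B_1(x)$ contains the ball of radius $e^{-\eps/32}$ about $O$. Put $T=\log(8/\eps)$ and $\varrho=Ke^{-t}$. After a rotation,
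\begin{equation}\label{e:sec}
\Gamma_t\subset\{|\omega_1|\le C(n)/\varrho\},\qquad\lambda_1(\Gamma_t)\ge(1-\eps)\varrho^2,\qquad\eps/16\le t\le T .
\end{equation}
To check the second assertion, take $\phi\in C_0^\infty(\Gamma_t)$ and a fixed nonzero $f\in C_0^\infty(1-\eps/4,1)$. The function $f(e^t|\xi|)\phi(\xi/|\xi|)$ is supported in $D$. Using it as a trial function gives $\varrho^2\le(1-\eps/4)^{-2}\lambda_1(\Gamma_t)+C_\eps$.

Choose smooth functions $\chi(t),\zeta(t)$ with values in $[0,1]$, independent of $K$. Let $\chi=1$ for $t\le T-\log2$ and $\chi=0$ for $t\ge T$. Let $\zeta=0$ for $t\le\eps/16$ and $\zeta=1$ for $t\ge\eps/8$. We apply Lemma~\ref{l:weight} to $\zeta u$ with
\[
z=(1+\eps)\varrho\chi,\qquad\kappa=\eps^{-3/2}K^{-1},\qquad Z=C_\eps K .
\]
The last term in \eqref{e:weight} is then at most $C_\eps K^{-1}\int_0^T\cN_K\,dt$.

For $t\ge T$ we have $z=0$, so $\cQ\ge\|(P-2)w\|^2\ge c\|w\|^2$ by Lemma~\ref{l:uc}(i). Now let $\eps/16\le t\le T$. By \eqref{e:A}, \eqref{e:sec} and Lemma~\ref{l:uc}(ii),
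\[
\ip{\cA(a)w}{w}\ge c_0\big(\varrho^4\|w\|^2+\varrho^2\|\nabla_\omega w\|^2\big),
\]
where $c_0=c_0(n)$ does not depend on $\eps$. Since $\varrho\ge z/(1+\eps)$, \eqref{e:sec} also gives $P-z^2\ge\eps\Lambda-4\eps z^2$ on $\mathring W_2^1(\Gamma_t)$. Therefore
\[
\cQ\ge c_0\big(\varrho^4\|w\|^2+\varrho^2\|\nabla_\omega w\|^2\big)+2\eps\|\nabla_\omega w_t\|^2+(1+4\kappa z)\|w_{tt}\|^2-q\|w_t\|^2,
\]
where $q=(4+8\eps+16\eps\kappa z)z^2$. As $z\le2\varrho$ and $\eps K/8\le\varrho\le K$,
\[
q^2\le C(n)\varrho^4\kappa z\Big(\frac1{\kappa\varrho}+\eps^2\kappa\varrho\Big)\le9C(n)\sqrt\eps\,\varrho^4\kappa z .
\]
Fix $\eps$ so that $q^2\le c_0\varrho^4\kappa z$. We have $q=0$ for $t\ge T$ and $|q'|\le C_\eps K^2$, whence
\begin{align*}
\int_0^Tq\|w_t\|^2dt&=-\int_0^T\big(q\ip{w}{w_{tt}}+q'\ip{w}{w_t}\big)dt\\
&\le\int_0^T\Big(\frac{c_0}2\varrho^4\|w\|^2+\frac{\kappa z}2\|w_{tt}\|^2+\frac{C_\eps}K\cN_K\Big)dt .
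\end{align*}
Also $\|\nabla_\omega w_t\|^2\ge(1-\eps)\varrho^2\|w_t\|^2$ by \eqref{e:sec}. For large $K$ we conclude that
\[
\int_0^\infty\cQ\,dt\ge c_\eps\int_0^T\cN_K\,dt+c\int_T^\infty\|w\|^2dt,
\]
and the last term in \eqref{e:weight} is absorbed.

The other term on the right of \eqref{e:weight} is supported where $\eps/16\le t\le\eps/8$. As in Lemma~\ref{l:decay}, it is at most $CK^C\exp(2\int_0^{\eps/8}z\,dt)$. Finally,
\[
\int_{\eps/8}^Tz\,dt\ge(1+\eps)(1-3\eps/8)K\ge(1+\eps/2)K .
\]
It follows that $\|u\|_{L^2(B_{\eps/8})}\le CK^Ce^{-(1+\eps/2)K}$. By \eqref{e:MM} with $R=\eps/16$, the lemma holds with $\eps_0=\eps/3$ and $K$ large.
\end{proof}

From now on $\eps_0$ and $K$ are fixed. A \emph{cell of size $L$ with centre $p$} is an open convex set $D\subset\Omega$ such that
\[
B_{L/(2K)}(p)\subset D,\qquad\operatorname{diam}D\le2L,\qquad\lambda_1(D)\le K^2/L^2 .
\]
The last condition implies that a centre exists. Between two cells, a positive superharmonic function varies at a rate which can exceed $K/L$ only slightly.

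\begin{lemma}\label{l:cell}
Let $v>0$ be superharmonic and locally Lipschitz in $\Omega$, with
\begin{equation}\label{e:loglip}
|\nabla\log v|\le C_0/d .
\end{equation}
Let $D,D'$ be cells of sizes $L\le L'$ with centres $p,p'$. Then for every $\delta>0$,
\[
\Big|\log\frac{v(p)}{v(p')}\Big|\le(1+\delta)\frac KL\dist(D,D')+C(n,C_0,\delta)\Big(1+\log\frac{L'}L\Big).
\]
\end{lemma}

\begin{proof}
Contract $D'$ with ratio $L/L'$ towards a point of $\bar D'$ nearest to $\bar D$. The result is a cell of size $L$ at the same distance from $D$. When the ratio is $s$, the moving centre satisfies $d\ge sL'/(2K)$, and its speed is at most $2L'$. By \eqref{e:loglip}, $\log v$ changes along its path by at most $4KC_0\log(L'/L)$. So we may assume that $L=L'$ and, after scaling, that $L=K$. Since $|p-p'|\le\dist(D,D')+4K$, it suffices to prove the bound $(1+\delta)|p-p'|+C$.

Put $D_s=(1-s)D+sD'$ and $p_s=(1-s)p+sp'$. By \eqref{e:BL}, $D_s$ is a cell of size $K$ with centre $p_s$. Take an integer $J\ge3$ such that $\theta=1/J$ satisfies $(1-2\theta)^{-1}\le1+\delta$. For $0\le i<J$ let
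\[
I=[p_{i/J},p_{(i+1)/J}],\qquad s=i/(J-1),\qquad W=D_s-p_s .
\]
Then $B_{1/2}\subset W\subset B_{2K}$ and
\[
I+(1-\theta)W=(1-\theta)D_s+\theta[p,p']\subset\Omega .
\]
Consequently $d\ge\theta/2$ on $I+(1-2\theta)W$.

Choose coordinates $(\xi',\xi_n)$ in which $I=\{0\}\times[0,l]$. We show that
\begin{equation}\label{e:step}
v(0,l)\ge c\,e^{-(1+\delta)l}v(0,0).
\end{equation}
For $l\le4K+2$ this follows from \eqref{e:loglip}. For larger $l$, let $\Sigma\subset\RR^{n-1}$ be the projection of $(1-2\theta)W$ along $I$. Its first eigenvalue $k^2$ satisfies $c\le k\le1+\delta$, because $(1-2\theta)W\subset\Sigma\times\RR$. Let $\phi$ be the positive eigenfunction with maximum one.

The cylinder $\Sigma\times[2K,l-2K]$ is contained in $I+(1-2\theta)W$. By \eqref{e:loglip}, $v\ge cv(0,0)$ on its lower base. The maximum principle gives, in the cylinder,
\[
v(\xi)\ge c\,v(0,0)\,\phi(\xi')\,\frac{\sinh k(l-2K-\xi_n)}{\sinh k(l-4K)} .
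\]
Take $\xi_n=l-2K-1$ and $\phi(\xi')=1$, and use \eqref{e:loglip} once more. This proves \eqref{e:step}. The same inequality holds with the ends of $I$ interchanged, and multiplying over $i$ completes the proof.
\end{proof}

\section{Estimates for the Green function of the Dirichlet problem}

We begin with a rough bound. Let $B=B_R(y)$ with $R\ge2d(y)$. By convexity, a fixed portion of $B$ lies outside $\Omega$. Poincar\'e's inequality gives $\|u\|_{L^2(B)}\le CR^2\|\Delta u\|_{L^2(\Omega)}$ for $u\in\mathring W_2^2(\Omega)$. Hence the Green operator satisfies
\begin{equation}\label{e:L2}
\|Gf\|_{L^2(B)}\le C(n)R^4\|f\|_{L^2(B)}\qquad\text{if }f=0\text{ outside }B .
\end{equation}
This does not require the smoothness of $\po$. Now let $r=|x-y|\ge d(y)/6$. By \eqref{e:L2}, \eqref{e:MM} and duality, the norm of $G(x,\cdot)$ in $L^2(B_{r/3}(y))$ is at most $Cr^{4-n/2}$. A second application of \eqref{e:MM} yields
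\begin{equation}\label{e:rough}
|G(x,y)|\le C(n)\,d(y)^2|x-y|^{2-n}\qquad\text{if }d(y)\le6|x-y| .
\end{equation}

\begin{proposition}\label{p:far}
If $x,y\in\Omega$ and $\max\{d(x),d(y)\}\le4|x-y|$, then
\[
|G(x,y)|\le C(n)\,d(x)d(y)g(x,y).
\]
\end{proposition}

\begin{proof}
Put $r=|x-y|$. A large number $M=M(n)$ will be fixed at the end. Constants which may depend on it are written $C_M$, $c_M$.

\medskip\noindent\emph{Step 1: moving away from the boundary.}
The function $\rho(x,R)=\max_{\bar B_R(x)}d$ is concave in $R$ and positive at $R=0$. Thus $\rho(x,R)/R$ decreases from $\infty$ to $0$.

Suppose that radii $R_x,R_y\le r/100$ satisfy $\rho(x,R_x)\ge R_x/(101M)$ and $\rho(y,R_y)\ge R_y/(101M)$. Let $x^*,y^*$ be the corresponding maximum points of $d$. Apply Proposition~\ref{p:BH} first to $G(\cdot,y)$ and $g(\cdot,y)$, and then to $G(x',\cdot)$ and $g(x^*,\cdot)$. We get
\[
\frac{|G(x,y)|}{d(x)d(y)g(x,y)}\le C_M\sup_{x',y'}\frac{|G(x',y')|}{d(x^*)d(y^*)g(x^*,y^*)},
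\]
where $x'\in\Omega\cap B_{10R_x}(x)$ and $y'\in\Omega\cap B_{10R_y}(y)$. It remains to choose the radii so that, for all such $x',y'$,
\begin{equation}\label{e:goal}
|G(x',y')|\le C_M\,d(x^*)d(y^*)g(x^*,y^*).
\end{equation}

Assume first that one of the numbers $\rho(x,r/100)$, $\rho(y,r/100)$ is at least $r/(100M)$. By concavity the other is at least $r/(10100M)$, so we may take $R_x=R_y=r/100$. Then $d\ge c_Mr$ on $[x^*,y^*]$, and Harnack's inequality gives $g(x^*,y^*)\ge c_Mr^{2-n}$. Now \eqref{e:goal} follows from \eqref{e:rough}.

In the remaining case, define $R_x,R_y<r/100$ by $\rho(x,R_x)=R_x/M$ and $\rho(y,R_y)=R_y/M$. Then $d(x^*)=R_x/M$, $d(y^*)=R_y/M$, and for all $\xi$,
\begin{equation}\label{e:thin}
d(\xi)\le M^{-1}\min\{R_x+|\xi-x|,\ R_y+|\xi-y|\}.
\end{equation}

\noindent\emph{Step 2: a chain along which $G$ grows.}
For $\xi\in\Omega$, the quantity $L^2\lambda_1(\Omega\cap B_L(\xi))$ is continuous in $L$. It equals $\lambda_1(B_1)$ for small $L$ and tends to infinity with $L$. Choose $L(\xi)$ for which it equals $K^2$. Then $\Omega\cap B_{L(\xi)}(\xi)$ is a cell of size $L(\xi)$. Put $\eta=4K/M$ and assume that $\eta\le1/20$. Applying \eqref{e:thin} at the centre of this cell, we find
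\begin{equation}\label{e:L}
L(\xi)\le\eta\min\{R_x+|\xi-x|,\ R_y+|\xi-y|\}.
\end{equation}

Let $u=G(\cdot,y')$ and $x_0=x'$. We may suppose that $u(x_0)\ne0$. As long as $|x_j-y|>20R_y$, put $L_j=L(x_j)$ and $D_j=\Omega\cap B_{L_j}(x_j)$, and let $p_j$ be a centre of $D_j$. By \eqref{e:L}, $\bar B_{L_j}(x_j)$ does not meet $B_{18R_y}(y)$. Lemma~\ref{l:SV} therefore provides $x_{j+1}\in\bar D_j\cap\Omega$ with
\[
|u(x_{j+1})|\ge e^{(1+\eps_0)K}|u(x_j)| .
\]
By \eqref{e:rough}, $|u|\le CR_y^{4-n}$ outside $B_{18R_y}(y)$. So the process stops at some $N\ge1$ with $|x_N-y|\le20R_y$, and
\begin{equation}\label{e:upper}
|G(x',y')|\le CR_y^{4-n}e^{-(1+\eps_0)KN}.
\end{equation}

Iterating \eqref{e:L} from the two ends of the chain gives
\[
R_x+|x_j-x|\le11R_xe^{\eta N},\qquad R_y+|x_j-y|\le21R_ye^{2\eta N},\qquad0\le j\le N .
\]
Let $L^*=L_{j^*}$ be the largest of $L_0,\dots,L_{N-1}$. The distances $|x_N-x_0|$, $|x_N-x|$ and $|x_0-y|$ all exceed $r/2$. Hence
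\begin{equation}\label{e:size}
\frac r{2N}\le L^*,\qquad\max\{r,L^*\}\le Ce^{2\eta N}\min\{R_x,R_y\}.
\end{equation}

\noindent\emph{Step 3: the two ends of the chain.}
Consider the superharmonic function
\[
v=\min\{1,\ d(y^*)^{n-2}g(\cdot,y^*)\}.
\]
It equals one in $B_{cd(y^*)}(y^*)$. At any point $\xi$ outside this ball, $g(\cdot,y^*)$ is positive and harmonic in $B_{c'd(\xi)}(\xi)$. Thus \eqref{e:loglip} holds with $C_0=C_0(n)$.

We add a cell at each end of the chain. Let $D_{-1}$ be the ball of radius $d(x^*)/N$ centred at $p_{-1}=x_0+(x^*-x_0)/N$. Let $D_N$ be the ball of radius $d(y^*)/N$ centred at $p_N=x_N+(y^*-x_N)/N$. Both lie in $\Omega$ by convexity. They are cells whose sizes $L_{-1},L_N$ are $K\lambda_1(B_1)^{-1/2}$ times their radii. By \eqref{e:size},
\begin{equation}\label{e:ends}
0\le\log\frac{L^*}{L_i}\le2\eta N+\log N+C_M,\qquad i=-1,N .
\end{equation}
By \eqref{e:loglip} and the concavity of $d$,
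\begin{equation}\label{e:ends2}
\Big|\log\frac{v(x^*)}{v(p_{-1})}\Big|+\Big|\log\frac{v(y^*)}{v(p_N)}\Big|\le C_M\log N .
\end{equation}
For $-1\le i<k\le N$ we have
\begin{equation}\label{e:dist}
\dist(D_i,D_k)\le\dist(D_i,x_{i+1})+\sum_{i<j<k}L_j+\dist(x_k,D_k).
\end{equation}
The first term on the right is zero unless $i=-1$, when it is at most $C_ML_{-1}$. The last is zero unless $k=N$, when it is at most $C_ML_N$.

\medskip\noindent\emph{Step 4: the lower bound for $g$.}
Applying Lemma~\ref{l:cell} to every pair of consecutive cells would lose a constant at each of the $N$ steps. We apply it only when the size has grown by a definite factor.

Fix $\delta>0$ by $(1+\delta)^2=1+\eps_0/2$. Start with $i_0=-1$. While $i_m<j^*$, let $i_{m+1}$ be the least $j>i_m$ such that $L_j>(1+\delta)L_{i_m}$ or $j=j^*$. The sizes $L_{i_m}$ do not decrease, and there are at most $1+\log(L^*/L_{-1})/\log(1+\delta)$ steps. By \eqref{e:dist},
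\[
\dist(D_{i_m},D_{i_{m+1}})\le(1+\delta)(i_{m+1}-i_m)L_{i_m},
\]
with the additional term $C_ML_{-1}$ when $m=0$. Summing the estimates of Lemma~\ref{l:cell}, we obtain
\[
\Big|\log\frac{v(p_{-1})}{v(p_{j^*})}\Big|\le\Big(1+\frac{\eps_0}2\Big)K(j^*+1)+C_1\log\frac{L^*}{L_{-1}}+C_M,
\]
where $C_1$ depends only on $n$. The same construction, run backwards from the index $N$, gives
\[
\Big|\log\frac{v(p_N)}{v(p_{j^*})}\Big|\le\Big(1+\frac{\eps_0}2\Big)K(N-j^*)+C_1\log\frac{L^*}{L_N}+C_M .
\]
Recall that $v(y^*)=1$, and that $\log(R_y/R_x)\le2\eta N+C$ by \eqref{e:size}. Together with \eqref{e:ends} and \eqref{e:ends2}, these inequalities show that
\[
\log\frac{R_y}{R_x\,v(x^*)}\le\Big[\Big(1+\frac{\eps_0}2\Big)K+(4C_1+2)\eta\Big]N+C_M(1+\log N).
\]
Now fix $M$ so large that $(4C_1+2)\eta\le\eps_0K/4$. The right side is then at most $(1+\eps_0)KN+C_M$, with a larger $C_M$. Consequently,
\[
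d(x^*)d(y^*)g(x^*,y^*)\ge d(x^*)d(y^*)^{3-n}v(x^*)\ge c_MR_y^{4-n}e^{-(1+\eps_0)KN}.
\]
Comparison with \eqref{e:upper} proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Omega$ be any bounded convex domain, and exhaust it by an increasing sequence of smooth convex domains $\Omega_k$. The variational solutions in $\Omega_k$ converge in $\mathring W_2^2(\Omega)$ to the solution in $\Omega$. Hence the Green functions $G_k$ converge to $G$ as distributions. Off the diagonal they satisfy $(\Delta_x^2+\Delta_y^2)G_k=0$, so the convergence is locally uniform there. Since $d_k\le d$ and $g_k\le g$, Proposition~\ref{p:far} holds in $\Omega$.

By symmetry we may assume that $d(x)\le d(y)$. Let $|x-y|\ge d(y)/2$. Proposition~\ref{p:far} applies at every point of $B_{d(x)/16}(x)\times B_{d(y)/16}(y)$. By Harnack's inequality, $|G|\le Cd(x)d(y)g(x,y)$ on this set. The interior estimates for biharmonic functions, used in each variable, give \eqref{e:main}.

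Let $|x-y|<d(y)/2$, and rescale so that $d(y)=1$. Put $B=B_1(y)$, and let $\Phi$ be the standard fundamental solution of $\Delta^2$. The kernel $G(\xi,\xi')-\Phi(\xi-\xi')$ is biharmonic in each variable on $B\times B$. By \eqref{e:L2}, it defines an operator of norm at most $C(n)$ on $L^2(B)$. Interior estimates then show that
\begin{equation}\label{e:near}
|\nabla_x^i\nabla_y^jG(x,y)|\le|\nabla^{i+j}\Phi(x-y)|+C(n).
\end{equation}
Since $i+j\le2$ and $|x-y|<1/2$, the right side is at most $Cg_B(x,y)\le Cg(x,y)$, where $g_B$ is the harmonic Green function of $B$. As $1/2\le d(x)\le1$, this is \eqref{e:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $F\in C_0^\infty(\Omega;\RR^n)$ we have
\[
\nabla u(x)=-\int_\Omega\nabla_x\nabla_yG(x,y)F(y)\,dy .
\]
Part (a) follows from \eqref{e:mixed} and approximation in $L^2$.

For (b) we must show that
\[
|G(x,y)|\le C\int_\Omega g(x,\xi)g(\xi,y)\,d\xi .
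\]
Assume that $d(x)\le d(y)$. If $|x-y|\ge d(y)/2$, then by Harnack's inequality the integral over $B_{d(y)/4}(y)$ is at least $c\,d(y)^2g(x,y)$, and we use \eqref{e:main}. Otherwise rescale so that $d(y)=1$. The integral is then at least $\int_Bg_B(x,\xi)g_B(\xi,y)\,d\xi$. As a function of $x\in B$, the latter is positive and differs from $\Phi(x-y)$ by a smooth function. It is therefore at least $c(1+|\Phi(x-y)|)$ for $|x-y|\le1/2$, and we use \eqref{e:near}.

In (c), Green's formula gives $u(x)=-\int_{\po}\Delta_yG(x,y)\,\partial_\nu u(y)\,dS_y$. Divide the inequality $|\nabla_xG(x,y)|\le Cd(y)g(x,y)$ by $d(y)^2$, and let $y$ approach the boundary along a normal. We obtain $|\nabla_x\Delta_yG(x,y)|\le C|\partial_{\nu_y}g(x,y)|$ on $\po$. This proves (c), because $d\mu_x=|\partial_{\nu_y}g(x,y)|\,dS_y$.
\end{proof}

\end{document}
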